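# Deterministic Hermite and Smith forms of integer matrices in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Smith form, rank and determinant of an $n\times n$ integer matrix with $b$-bit entries, and its Hermite form if it is nonsingular, deterministically in $\tilde O(n^\omega b)$ bit operations. This cost was previously known only with randomization. For the two normal forms, the best deterministic bound was $\tilde O(n^{\omega+1}b)$, from 1996. We also compute the exact inverse in $\tilde O(n^3b)$ bit operations, whatever the condition number. The main tool is an exact compression of Schur complements that trades dimension for bit length without lattice reduction.

## 1. Introduction

Fix $\omega\in(2,3]$ such that $n\times n$ matrices over any commutative ring can be multiplied in $O(n^\omega)$ operations. Multiplying integer matrices with $b$-bit entries then takes $\tilde O(n^\omega b)$ bit operations, where $\tilde O$ hides factors polylogarithmic in the input size. A long-standing goal is to solve the basic problems of integer linear algebra at this cost.

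### Previous work

Birmpilis, Labahn and Storjohann [4] gave a Las Vegas algorithm for the Hermite form with cost $\tilde O(n^3b)$. They asked for exponent $\omega$, and for a deterministic algorithm. Labahn and Storjohann [10] recently reached exponent $\omega$, again with randomization. The best previous bounds known to us are as follows, up to logarithmic factors.

| Problem | Las Vegas | Deterministic |
|---|---|---|
| Hermite form (full column rank) | $n^\omega b$ [10] | $n^{\omega+1}b$ [19] |
| Smith form | $n^\omega b$ if nonsingular [2, 3] | $n^{\omega+1}b$ [14] |
| Determinant | $n^\omega b$ [16] | $n^{\omega(2)}b$ [13] |
| Rank | $n^\omega b$ [17] | $n^{\omega+1}b$ (multimodular) |
| Inverse | $n^3(b+\log\kappa)$ [18] | $n^{\omega(2)}b$ [8, 13] |

Here $\kappa$ is the condition number, whose logarithm can be of order $nb$. The number $\omega(2)$ is the exponent of an $n\times n$ by $n\times n^2$ product, and $3\le\omega(2)<3.2501$. Reuter [13] asks whether randomization is needed to reach $n^\omega b$ for the determinant.

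Deterministic algorithms with exponent $\omega$ were known for testing unimodularity [12], for solving a nonsingular system [1], and for the determinant and Hermite form of polynomial matrices [9]. Villard [20] recently computed the determinant and characteristic polynomial without divisions in $O(n^\omega)$ *ring* operations. His scheme may well adapt to the bit complexity of the determinant. We do not use it, and it does not concern the normal forms.

### Results

We use the row Hermite form, as in [4]. For full column rank it is the upper triangular basis $H$ of the row lattice with positive diagonal and $0\le H_{ij}<H_{jj}$ for $i<j$.

**Theorem 1.** *Let $A$ be an integer matrix with at most $n$ rows and columns and $b$-bit entries. The following can be computed deterministically in $\tilde O(n^\omega b)$ bit operations:*

1. *the Smith form, the rank, and the lexicographically first row and column bases;*
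2. *the Hermite form if $A$ has full column rank, and its pivot columns in general;*
3. *the determinant if $A$ is square, and a Smith massager [3] if $A$ is nonsingular;*
4. *the leading principal minors up to the first that vanishes and, for symmetric $A$, whether $A$ is positive definite or positive semidefinite.*

*For an $n'\times n$ matrix of rank $n$, the Hermite and Smith forms cost $\tilde O(n'n^{\omega-1}b)$.*

**Theorem 2.** *Let $A\in\mathbb Z^{n\times n}$ be nonsingular with $b$-bit entries. After deterministic preprocessing of cost $\tilde O(n^\omega b)$, any entry of $A^{-1}$ can be computed exactly in $\tilde O(nb)$ bit operations. In particular, $A^{-1}$ can be computed deterministically in $\tilde O(n^3b)$ bit operations.*

Theorem 1 answers both questions of [4] at once. Its bound for the Hermite form cannot be beaten without faster matrix multiplication, because the Hermite form of
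$$\begin{pmatrix}I&A&0\\0&I&B\\0&0&qI\end{pmatrix}$$
contains $-AB\bmod q$. The bound of Theorem 2 matches the worst-case output size up to logarithmic factors. To our knowledge it is new even for randomized algorithms.

### The idea

The randomized Smith form algorithms probe the group $\mathbb Z^n/A\mathbb Z^n$ with random vectors. We instead pass through the leading blocks of the matrix in $c$ steps, where $c$ is a large constant.

Suppose we know the group of one leading block. The next Schur complement has dimension $n/c$, but its entries have about $nb$ bits, so we cannot afford to write it down. We show that, up to a small scalar, it is also a Schur complement in an integer matrix of dimension $O(n/c)$ with $O(cb)$-bit entries. A recursive call on that matrix gives the group of the next leading block. The $c$ subproblems have total size
$$c\cdot O\big((n/c)^\omega\, cb\big)=O(c^{2-\omega})\,n^\omega b,$$
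so the cost decreases geometrically. Section 4 carries this out for well-conditioned matrices, and Section 5 removes that assumption.

## 2. Tools

All algorithms are deterministic. Logarithms have base 2, $\|\cdot\|$ is the spectral norm, and $\mathbf e_i$ is a standard generator. Lemmas have parameters $n$ and $b\ge\log 2n$. Dimensions are at most $n$ unless stated otherwise. When a dimension $n'\ge n$ occurs, we assume $b\ge\log 2n'$. *Within budget* means in $\tilde O(n^\omega b)$ bit operations. We freely apply lemmas with parameters $O(n)$ and $\tilde O(b)$.

A square integer matrix is **$b$-tame** if $\|A\|,\|A^{-1}\|\le2^b$. The **row weight** of a matrix is the sum, over its rows, of the largest bit length in the row. Column weight is defined likewise. The **$E$-part** of a positive integer or finite abelian group is its part supported on the primes dividing $E$.

A **Smith group** is a group $\Gamma=\bigoplus_{i=1}^n\mathbb Z/s_i$ with $s_{i+1}\mid s_i$. Note the decreasing order. Trivial summands may be added or dropped, and elements are stored as reduced column vectors. If $|\Gamma|\le2^{nb}$, then
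$$\log s_k\le nb/k.\tag{1}$$

For $A$ of full row rank with $n$ rows, let $\mathcal L(A)$ be its column lattice and put $G(A)=\mathbb Z^n/\mathcal L(A)$. A **decomposition** of $G(A)$ is a triple $(S,U,W)$ of integer matrices such that:

- $S=\operatorname{diag}(s_i)$ defines a Smith group $\Gamma$;
- row $i$ of $U$ is reduced modulo $s_i$, and $x\mapsto Ux$ induces an isomorphism $G(A)\to\Gamma$;
- the columns $w_i$ of $W$ have $O(b)$-bit entries and satisfy $Uw_i=\mathbf e_i$ in $\Gamma$.

A decomposition of the $E$-part is defined in the same way, with $U$ vanishing on the complementary part and the $w_i$ representing elements of the $E$-part. Decompositions for disjoint sets of primes combine: multiply the $s_i$, apply Chinese remaindering to the rows of $U$, and add the $w_i$.

We use three standard facts.

**(F1)** Integer arithmetic, extended gcds and Chinese remaindering take softly linear time [7]. So does computing the $E$-part of $s$, which is $\gcd(s,E^{\lceil\log s\rceil}\bmod s)$.

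**(F2)** Let $k\le h\le n$. The product of an $n\times h$ matrix with $\tilde O(nb/h)$-bit entries and an $h\times k$ matrix with $\tilde O(nb/k)$-bit entries is within budget. Indeed, cutting the entries of the second factor into $\lceil h/k\rceil$ pieces gives cost $\tilde O(n^2h^{\omega-2}b)$. Also within budget are the transposed product, and a $k\times n$ by $n\times k$ product with $\tilde O(nb/k)$-bit entries.

When index $i$ requires $\tilde O(nb/i)$ bits, we work *by ranges*: we treat the $O(\log n)$ ranges $h\le i<2h$ separately.

**(F3)** For $M\in(\mathbb Z/q)^{k\times k}$, invertible $P,Q$ with $PMQ$ in Smith form can be computed deterministically in $\tilde O(k^\omega\log q)$ bit operations [15, Chapter 7]. We normalize the diagonal to a decreasing chain of divisors of $q$.

For a $k\times n'$ matrix with $n'\ge k$, we obtain $P$, the Smith form and the first $k$ columns of $Q$ in $\tilde O(n'k^{\omega-1}\log q)$ bit operations. To do so, repeatedly apply the square case to $2k$ columns padded with zero rows, which eliminates $k$ columns. At the end, apply the stored transformations in reverse order to the $k$ surviving columns. In particular, this finds a right inverse modulo $q$ when one exists.

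### Numerical elimination

For a square matrix $K$ and an index set $J$, the **pivot** $\pi_j$ is the principal minor on $J_{<j}\cup\{j\}$ divided by the principal minor on $J_{<j}=\{i\in J:i<j\}$. If $K$ is positive definite, then $\pi_j$ is the minimum of $x^TKx$ over vectors $x$ supported on $J_{<j}\cup\{j\}$ with $x_j=1$.

The next lemma is recursive Cholesky factorization that skips small pivots. Its error analysis is of the kind used in [6].

**Lemma 3.** *Let $K$ be symmetric of order $k$ with $2^{-t}I\preceq K\preceq2^tI$, let $p>t\ge\log2k$, and let $\theta\in\{0,3\}$. From $K$ to $O(p)$ bits we can compute, in $\tilde O(k^\omega p)$ bit operations, a set $J$ and a square dyadic matrix $Y$ such that*
$$\|Y^TK_{JJ}Y-I\|\le2^{-p},\qquad \pi_j\ge\theta-2^{-p}\ \ (j\in J),\qquad \pi_j\le\theta+2^{-p}\ \ (j\notin J).$$

The first inequality implies $\|YY^T-K_{JJ}^{-1}\|\le2^{t-p}$. For $\theta=0$ the set $J$ contains every index, so the lemma gives approximate inverses.

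*Proof.* A symmetric perturbation of norm $\delta\le 2^{-t-1}$ leaves $K$ between $(1-2^t\delta)K$ and $(1+2^t\delta)K$. It therefore changes the pivots and $Y^TK_{JJ}Y$ by at most $2^{O(t)}\delta$. So we may treat the approximation as the exact input, with $t$ increased by one.

For $k=1$, compare with $\theta$ and take an inverse square root. Otherwise put $p'=p+Ct$ for a large constant $C$. Recurse on the first half of the indices with precision $p'$, obtaining $J_1,Y_1$. Let $R$ be the second half, and put
$$F=K_{J_1J_1}^{-1}K_{J_1R},\qquad K'=K_{RR}-K_{RJ_1}F.$$
Using $Y_1Y_1^T$, approximate both to within $2^{O(t)-p'}$. The Schur complement $K'$ obeys the same spectral bounds as $K$, and its pivots are the remaining pivots of $K$. Recurse on its symmetric approximation, taken as exact input, with parameters $t+1$ and $p'$. This gives $J_2,Y_2$. Return
$$J=J_1\cup J_2,\qquad Y\approx\begin{pmatrix}Y_1&-F_{*J_2}Y_2\\0&Y_2\end{pmatrix}.$$

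With the exact $F$ we would have $Y^TK_{JJ}Y=\operatorname{diag}(Y_1^TK_{J_1J_1}Y_1,\;Y_2^TK'_{J_2J_2}Y_2)$. All matrices involved have norm $2^{O(t)}$, so all errors are $2^{O(t)-p'}\le2^{-p}$. The recursion has depth $O(\log k)$, so the precision stays $O(p\log2k)$. Each call makes two half-size calls and $O(1)$ products, which gives the cost. ∎

If $A$ is $b$-tame, we can thus approximate $A^{-1}=(A^TA)^{-1}A^T$ to $\tilde O(b)$ bits within budget. For an integer matrix $B$ with $\tilde O(b)$-bit entries, choose an integer matrix $M$ within 1 of $A^{-1}B$ in each entry. Then
$$B=AM+R,\qquad\|R\|\le n\|A\|.$$
We call this **reducing $B$ modulo $A$**. In decompositions of tame matrices we always reduce $W$.

### Lifting and evaluation

The next lemma is high-order lifting [16]. Part (a) uses the variant of [12].

**Lemma 4.** *Let $A$ be a square integer matrix with $\|A\|\le2^b$. Let $B$ be an integer matrix with $k\le n$ columns and $O(nb/k)$-bit entries. Within budget we can compute:*

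*(a) $A^{-1}B\bmod q$, if $\log q=O(nb/k)$ and $q$ is a power of a given integer $2\le X\le2^b$ prime to $\det A$;*

*(b) $A^{-1}B$ to $O(nb/k)$ bits after the binary point, if $A$ is $b$-tame.*

*Proof.* (a) Replace $X$ by its least power that is at least $4n2^b$, and compute $A^{-1}\bmod X$ by (F3). Put $\ell_j=2^j-1$, $C_0=0$, $R_0=I$, and
$$M_j=A^{-1}R_j^2\bmod X,\qquad R_{j+1}=(R_j^2-AM_j)/X,$$
$$C_{j+1}=C_j(I+X^{\ell_j}R_j)+X^{2\ell_j}M_j.$$
By induction, $I=AC_j+X^{\ell_j}R_j$ and $\|R_j\|\le2n2^b$. We compute only the $M_j$ and $R_j$, until $q\mid X^{\ell_j}$. The recurrence for $C_j$ then evaluates $C_jB\bmod q$ with $O(\log 2n)$ products of type (F2).

(b) Put $X=2^b$, $C_0=0$ and $R_0=XI$. Reduce $R_j^2$ modulo $A$ to get $R_j^2=AM_j+R_{j+1}$, and set $C_{j+1}=C_j(X^{2^j}I+R_j)+M_j$. By induction,
$$X^{2^j}I=AC_j+R_j,\qquad\|R_j\|\le n2^b.\tag{2}$$
Thus $X^{-2^j}C_jB$ is accurate enough for some $2^j=O(n/k)$. Evaluate $C_jB$ exactly from the recurrence, again by (F2). ∎

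The next lemma is a form of partial linearization, as used in [3, 10].

**Lemma 5.** *Let $Z$ be an integer matrix of row weight at most $nb$. Within budget we can compute:*

*(a) all sums $\sum_iZ_{ij}g_i$, for given $g_1,\dots,g_n$ in a Smith group of order at most $2^{nb}$;*

*(b) a matrix of norm at most $n\|A\|$ whose columns are congruent to those of $WZ$ modulo $\mathcal L(A)$, if $A$ is $b$-tame and $W$ has $b$-bit entries.*

*Proof.* Expand the rows of $Z$ in signed digits in base $X=2^b$. This gives a matrix $Z'$ with $b$-bit entries and at most $2n$ rows, indexed by pairs $(i,r)$.

(a) Compute the corresponding elements $X^rg_i$ successively, each in time $\tilde O(nb)$. They form a matrix of row weight $O(nb)$. Expand its rows in base $X$, multiply by $Z'$, recombine and reduce.

(b) By (2), multiplication by $R_j$ acts as $X^{2^j}$ on $G(A)$. Start with one copy of column $w_i$ for each pair $(i,r)$. For each $j$, multiply by $R_j$ the columns for which bit $j$ of $r$ is set, and reduce modulo $A$. This gives reduced representatives of all $X^rw_i$. Multiply by $Z'$ and reduce. ∎

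In particular, we can apply a homomorphism between Smith groups of order at most $2^{nb}$ to $n$ elements within budget.

We also need a presentation of a Smith group with small entries. It is the gadget basis of Micciancio and Peikert [11].

**Lemma 6.** *Let $\Gamma=\bigoplus_{i=1}^m\mathbb Z/s_i$ and $X=2^t$. Let $\ell_i$ be the number of base-$X$ digits of $s_i$, so that $\ell=\sum\ell_i\le m+(\log|\Gamma|)/t$. Define $\gamma:\mathbb Z^\ell\to\Gamma$ by $\gamma(y)_i=\sum_{r<\ell_i}X^ry_{i,r}$. Then $\ker\gamma=\mathcal L(T)$ for an explicit $\ell\times\ell$ matrix $T$ with entries bounded by $X$. The entries of $T^{-1}$ are bounded by 4.*

*Proof.* Use one diagonal block per summand. For $s=\sum_{r<\ell}c_rX^r$, its columns are $X\mathbf e_r-\mathbf e_{r+1}$ for $0\le r<\ell-1$, followed by the digit vector $(c_r)$. The first $\ell-1$ columns generate the kernel of $y\mapsto\sum X^ry_r$ over $\mathbb Z$. Hence all the columns together generate $\ker\gamma$.

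Suppose $T(x,\xi)^T=y$ with all $|y_r|\le1$. Then $\xi=\sum X^ry_r/s$, so $|\xi|\le2$. The equations $Xx_r=x_{r-1}+y_r-\xi c_r$, with $x_{-1}=0$, give $|x_r|\le|x_{r-1}|/2+2\le4$. ∎

## 3. Groups whose primes are known

We first decompose the part of $G(A)$ that lies over a small modulus. Halving the dimension while doubling the precision follows the treatment of the prime 2 in [1].

**Lemma 7.** *Let $A\in\mathbb Z^{n\times n'}$ have rank $n$ and $\|A\|\le2^b$. Given a positive integer $E\le2^b$ and a positive multiple $d\le2^{nb}$ of $|G(A)|$, we can decompose the $E$-part of $G(A)$ in $\tilde O(n'n^{\omega-1}b)$ bit operations.*

*Proof.* Assume $E>1$. Start with $X=E$, and repeatedly multiply $X$ by its $(d/\gcd(d,X^n))$-part. One round doubles the valuation $v_p(X)$ for exactly those $p\mid E$ with $nv_p(X)<v_p(d)$. After $O(\log nb)$ rounds, the $E$-part of $d$ divides $X^n$, and $\log X\le3b$.

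Let $s_1,\dots,s_n$ be the invariant factors we seek. Since $s_i^i\mid X^n$,
$$s_i\mid X^{\lceil n/i\rceil}.\tag{3}$$
They are the invariant factors of $A$ over the principal ideal domain $\mathcal R$ of fractions with denominator prime to $X$.

*Invariant.* At stage $k$ we know $S_0=\operatorname{diag}(s_{k+1},\dots,s_n)$ and an integer matrix $\binom{Y}{U_0}$ that is invertible modulo $X$, such that:

- $Y$ has $k$ rows and is reduced modulo $X$;
- the rows $u_i$ $(i>k)$ of $U_0$ are reduced modulo $Xs_i$;
- $A_0=S_0^{-1}U_0A$ is integral, and its rows are independent modulo every prime dividing $X$.

The second condition shows that $A_0$ has $O(b)$-bit entries. We start with $k=n$ and $Y=I$.

*From $k$ to $h=\lfloor k/2\rfloor$.* Compute a right inverse $V_0$ of $A_0$ modulo $X$. Over $\mathcal R$, put
$$V=V_0(A_0V_0)^{-1},\qquad Z=YAV.$$
Then $A_0V=I$ and $\binom{Y}{U_0}AV=\binom{Z}{S_0}$. Index the columns of this matrix by $k+1,\dots,n$. For $l\le k<i$, its minor on rows $l,i+1,\dots,n$ and columns $i,\dots,n$ is $Z_{li}s_{i+1}\cdots s_n$. By Cauchy–Binet this minor is divisible by $s_i\cdots s_n$. Hence $ZS_0^{-1}$ has entries in $\mathcal R$. Put
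$$Y'=Y-ZS_0^{-1}U_0,\qquad B=Y'A.$$

We have $BV=0$ and $\mathcal R^{n'}=\ker A_0\oplus\operatorname{im}V$. Therefore $\operatorname{coker}A\cong\operatorname{coker}B\oplus\operatorname{coker}S_0$ over $\mathcal R$. So the invariant factors of $B$ are $s_1,\dots,s_k$.

Let $q=X^{\lceil n/(h+1)\rceil+1}$, and use (F3) to find a Smith form $PBQ$ modulo $q$. By (3), $Xs_i\mid q$ for $i>h$, so this reveals $s_{h+1},\dots,s_k$. For $h<i\le k$, let $u_i$ be row $i$ of $PY'$ reduced modulo $Xs_i$. Let the new $Y$ be the first $h$ rows of $PY'$ reduced modulo $X$. Invertibility modulo $X$ is preserved.

Each new row $u_iA/s_i$ is integral and is congruent modulo $X$ to row $i$ of $Q^{-1}$. So the new rows are independent modulo each $p\mid X$. They annihilate $V$ modulo $X$, whereas $A_0V=I$. Thus they remain independent when the rows of $A_0$ are added, and the invariant holds at $h$.

*Cost of a stage.* It suffices to know $Z$ modulo $q^2$, and $Y'$ and $B$ modulo $q$. Since $\log q=O(nb/k)$, the transpose of Lemma 4(a) gives $Z$. The products are covered by (F2), treating $U_0$ by ranges and cutting the dimension $n'$ into blocks of size $n$. The Smith form costs $\tilde O(n'k^{\omega-1}\cdot nb/k)$. There are $O(\log2n)$ stages.

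*The matrix $W$.* At $k=0$ write $U=U_0$ and $S=S_0$, and define $V$ as above. Then $AV=U^{-1}S$ over $\mathcal R$. Let $v_i$ be column $i$ of $V$ reduced modulo $s_i$. These columns are computed by ranges, using (3) and Lemma 4(a).

The vector $w_i=Av_i/s_i$ is integral, has $O(b)$-bit entries, and is killed by $s_i$ in $G(A)$. Since $A_0v_i\equiv\mathbf e_i\pmod{s_i}$,
$$Uw_i=SA_0v_i/s_i\in\mathbf e_i+S\mathbb Z^n.$$
So $U$ maps $G(A)$ onto $\bigoplus\mathbb Z/s_i$, whose order is that of the $E$-part. Finally, reduce the rows of $U$. ∎

**Lemma 8.** *Let $\Gamma$ be a Smith group of order at most $2^{nb}$, and let $K$ be the subgroup generated by $n'\ge n$ given elements. In $\tilde O(n'n^{\omega-1}b)$ bit operations we can compute:*

*(a) a Smith group $\Delta$, the values $\rho(\mathbf e_i)$ of a surjection $\rho:\Gamma\to\Delta$ with kernel $K$, and preimages of the standard generators of $\Delta$;*

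*(b) an isomorphism from $K$ to a Smith group, in a form that can be applied to any $n$ elements of $K$ within budget.*

*Proof.* (a) For each power of two $k\le n$, let $E_k$ be the largest divisor of $s_k$ prime to $s_{2k}$. Each prime dividing $|\Gamma|$ divides exactly one $E_k$. By Chinese remaindering, it suffices to treat each $E_k$-part separately.

That part has at most $2k$ summands, and $\log E_k\le t:=\lceil nb/k\rceil$ by (1). Lemma 6 presents it by a matrix $T$ of order at most $3k$. Let $D$ hold the base-$2^t$ digit vectors of the given elements in this part. The quotient we want is $G([T\ D])$. Lemma 7, with $E=E_k$ and $d=|\det T|$, decomposes it at cost
$$\tilde O(n'k^{\omega-1}t)\subseteq\tilde O(n'n^{\omega-1}b).$$
The values $\rho(\mathbf e_i)$ are the columns $(i,0)$ of the resulting $U$. The preimages are the $\gamma(w_j)$.

(b) Identify $\Gamma$ with its character group through the pairing $\sum_ix_iy_i/s_i\bmod1$. Write $\Delta=\bigoplus\mathbb Z/\delta_j$. The characters $x\mapsto\rho(x)_j/\delta_j$ generate $K^\perp$, and their coordinates are $s_i\rho(\mathbf e_i)_j/\delta_j$.

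Apply (a) to $\Gamma/K^\perp$, which is the character group of $K$. We obtain characters $\psi_j$ whose restrictions to $K$ form a basis of this group, with orders $\kappa_j$. Then $x\mapsto(\kappa_j\psi_j(x))_j$ is an isomorphism $K\to\bigoplus\mathbb Z/\kappa_j$.

To evaluate it, expand $x_i=\sum_rX^rx_{i,r}$ in base $X=2^b$. With braces denoting fractional parts,
$$\psi_j(x)\equiv\sum_{i,r}\{X^r\psi_{ji}/s_i\}\,x_{i,r}\pmod1.$$
There are at most $2n$ terms, and the sum is a multiple of $1/\kappa_j$. So it suffices to know the fractional parts to $\log\kappa_j+O(b)$ bits. They are segments of the binary expansions of the numbers $\psi_{ji}/s_i$, and are all found in time $\tilde O(n^2b)$. After scaling, they form a matrix of row weight $O(nb)$. Expand its rows in base $X$, multiply by the digit matrix of the inputs, and round. ∎

**Corollary 9.** *Let $M$ be $b$-tame with a known decomposition of $G(M)$. Let $A\in\mathbb Z^{n\times n'}$ have $b$-bit entries, with $\mathcal L(M)\subseteq\mathcal L(A)$. Then $G(A)$ can be decomposed in $\tilde O(n'n^{\omega-1}b)$ bit operations.*

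*Proof.* The group $G(A)$ is the quotient of $G(M)$ by the columns of $A$. Map these columns into the Smith group by Lemma 5(a), and apply Lemma 8(a). Compose $\rho$ with $U$ by Lemma 5(a). Multiply $W$ by the matrix of preimages by Lemma 5(b). ∎

## 4. Compression and the main recursion

The next lemma writes an inverse as an integer matrix plus a low-rank term, using only short numbers. It can be viewed as a truncated and linearized form of the outer product adjoint formula of [18].

**Lemma 10 (compression).** *Let $A$ be $b$-tame with decomposition $(S,U,W)$. Let $1\le m\le n$, $t=\lceil nb/m\rceil$ and $e=s_{m+1}\le2^t$. In $\tilde O(n^\omega t)$ bit operations we can compute integer matrices $N,Q,T,P,L$ with $O(t)$-bit entries such that*
$$eA^{-1}=N+QT^{-1}P,\qquad AQ=LT,\tag{4}$$
*and $T^{-1}PA$ is integral. The matrix $T$ is $O(t)$-tame of order at most $2m$, and $|\det T|=s_1\cdots s_m$.*

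*Proof.* Apply Lemma 6 with $X=2^t$ to the first $m$ summands, obtaining $T$ and $\gamma$. Let $P$ hold the base-$X$ digits of the first $m$ rows of $U$. Then $\gamma PA=0$, so $T^{-1}PA$ is integral.

By Lemma 5(b) with parameter $t$, compute a reduced matrix $L$ whose column $(i,r)$ is congruent to $eX^rw_i$. In $G(A)$ we have $Ly=e\sum_{i\le m}\gamma(y)_iw_i$. Hence $Q=A^{-1}LT$ is integral.

Since $ew_i=0$ in $G(A)$ for $i>m$, we also have $LPx=ex$ in $G(A)$ for all $x$. Hence $N=A^{-1}(eI-LP)$ is integral. These definitions give (4). By tameness, $Q$ and $N$ have $O(t)$-bit entries. We compute them from an approximate inverse by rounding. ∎

**Lemma 11 (extension).** *Let $M=\begin{pmatrix}A&B\\C&D\end{pmatrix}$, where $M$ and $A$ are $b$-tame and $D$ has order $m'\le m\le n$. Put $t=\lceil nb/m\rceil$. Given a decomposition of $G(A)$, we can decompose $G(M)$ using $\tilde O(n^\omega t)$ bit operations and one decomposition for an $O(t)$-tame matrix of order at most $3m$. The implied constants do not depend on $m$.*

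*Proof.* Let $F=D-CA^{-1}B$. We never compute $F$. Apply Lemma 10 and form
$$\widehat M=\begin{pmatrix}T&PB\\CQ&eD-CNB\end{pmatrix}.\tag{5}$$
By (4), the Schur complement of $T$ in $\widehat M$ is $eF$. As $F^{-1}$ is a block of $M^{-1}$, the block inversion formula shows that $\widehat M$ is $O(t)$-tame. Obtain a decomposition $(\widehat S,\widehat U,\widehat W)$ of $G(\widehat M)$.

We have
$$|\det\widehat M|=s_1\cdots s_m\,e^{m'}|\det F|,\qquad|\det M|=\Big(\prod_is_i\Big)|\det F|.$$
This determines $|\det M|$. Since $s_i\mid e$ for $i>m$, it also shows that the parts of $G(M)$ and $G(\widehat M)$ prime to $e$ have the same order.

*The $e$-part.* Apply Lemma 7 to $M$ with parameter $t$, $E=e$ and $d=|\det M|$.

*The part prime to $e$.* Put
$$\Phi=\begin{pmatrix}P&0\\-CN&eI\end{pmatrix},\qquad\Psi=\begin{pmatrix}L&0\\0&I\end{pmatrix}.$$
Equation (4) gives $AN=eI-LP$ and $NA=eI-QT^{-1}PA$. Block multiplication then yields
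$$\Phi M=\widehat M\begin{pmatrix}T^{-1}PA&0\\0&I\end{pmatrix},\qquad
\Psi\widehat M=M\begin{pmatrix}Q&-NB\\0&eI\end{pmatrix},\qquad
\Psi\Phi=eI-M\begin{pmatrix}N&0\\0&0\end{pmatrix}.$$
So $\Phi$ and $\Psi$ induce homomorphisms $G(M)\to G(\widehat M)\to G(M)$ whose composite is multiplication by $e$. On the parts prime to $e$, the map $\Phi$ is therefore injective. It is then bijective, with inverse $e^{-1}\Psi$.

Let $s_i'$ be the part of $\hat s_i$ prime to $e$. Choose $0\le a_i<\hat s_i$ with $ea_i\equiv1\pmod{s_i'}$ and $a_i\equiv0\pmod{\hat s_i/s_i'}$. A decomposition of the part of $G(M)$ prime to $e$ is given by the $s_i'$, the rows of $\widehat U\Phi$ reduced modulo $s_i'$, and representatives of the vectors $a_i\Psi\hat w_i$. Lemma 5 with parameter $O(t)$ computes these.

Combine the two parts and reduce $W$ modulo $M$. ∎

**Proposition 12.** *If $A$ is $b$-tame, then $G(A)$ can be decomposed within budget.*

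*Proof.* Let $c$ be a constant chosen below. If $n<c$, compute $d=|\det A|$ directly and apply Lemma 7 with $E=d$.

Otherwise put $M=AA^T$ and $m=\lceil n/c\rceil$. By eigenvalue interlacing, every leading principal block of $M$ is $2b$-tame. Starting from the empty block, at most $c$ applications of Lemma 11 decompose $G(M)$, each with one recursive call. Corollary 9 then decomposes $G(A)$.

The cost therefore satisfies
$$\mathcal T(n,b)\le c\,\mathcal T(6n/c,\;C_0cb)+\tilde O(c^2n^\omega b),$$
where $C_0$ does not depend on $c$. Since $\omega>2$, we can choose $c\ge12$ with $6^\omega C_0c^{2-\omega}\le1/2$. The sum of $n^\omega b$ over the calls then at least halves from each level to the next. The depth is $O(\log n)$, so bit lengths stay below $n^{O(1)}b$. The logarithmic factors are thus bounded uniformly over all calls. ∎

## 5. Removing the condition number

We show that the lattice of any nonsingular matrix contains the columns of a tame matrix that can be found within budget. The first step selects well-conditioned columns. The selection rule and its determinant bound are adapted from online ridge leverage scores [5].

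**Lemma 13.** *Let $M$ be positive definite of order $k\le n$, with $\|M\|\le2^{2b}$ and $\det M\ge2^{-2nb}$. Put $\tau=\lceil C(nb/k)\log2n\rceil$ for a large constant $C$. From $M$ to $O(\tau)$ bits we can find, within budget, a principal submatrix of order $\lceil k/2\rceil$ whose eigenvalues are at least $2^{-2\tau}$.*

*Proof.* Put $\varepsilon=2^{-2\tau}$, $P=\varepsilon(M+\varepsilon I)^{-1}$ and $K=I+6kP$. By the two hypotheses, at most $4nb/\tau$ eigenvalues of $M$ are below $2^{-\tau}$. So all eigenvalues of $P$ are at most 1, and all but at most $4nb/\tau$ of them are at most $2^{-\tau}$. For large $C$,
$$\log\det K\le(4nb/\tau)\log(1+6k)+12k^22^{-\tau}\le k/2.$$

Approximate $K$ using Lemma 3, then apply Lemma 3 to $K$ with $\theta=3$. We obtain $J$ with $\pi_j\ge2$ on $J$ and $\pi_j\le4$ off $J$. Since $K\succeq I$, we have $2^{|J|}\le\det K_{JJ}\le\det K$. Hence $|J|\le k/2$.

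Let $v_j=(6kP)^{1/2}\mathbf e_j$. The matrix determinant lemma gives
$$\pi_j=1+v_j^T\Big(I+\sum_{i\in J_{<j}}v_iv_i^T\Big)^{-1}v_j.$$
Thus $v_jv_j^T\preceq3\big(I+\sum_{i\in J}v_iv_i^T\big)$ for $j\notin J$. The same inequality is trivial for $j\in J$. Sum over $j$, and let $\Pi$ be the coordinate projection onto $J$:
$$6kP\preceq3k\big(I+6kP^{1/2}\Pi P^{1/2}\big).$$
Multiplying on both sides by $P^{-1/2}$ gives $2I\preceq I+M/\varepsilon+6k\Pi$. So $x^TMx\ge\varepsilon\|x\|^2$ whenever $x$ vanishes on $J$. Take any $\lceil k/2\rceil$ indices outside $J$. ∎

**Proposition 14.** *Let $A\in\mathbb Z^{n\times n}$ be nonsingular with $\|A\|\le2^b$. Within budget we can compute an integer matrix $Z$ and the product $\widetilde A=AZ$, such that $\widetilde A$ is $O(b)$-tame.*

*The matrix $Z$ has one block for each $k$ in the sequence $n,\lfloor n/2\rfloor,\dots,1$. That block has $\lceil k/2\rceil$ columns with $O((nb/k)\log2n)$-bit entries. In particular, $Z$ has column weight $O(nb\log^22n)$.*

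*Proof.* We perform block Gram–Schmidt and round the coefficients to integers. Let $\beta=b+\lceil\log4n\rceil$. We maintain a set $J_0$ of finished columns and an integer $n\times|J_0|$ matrix $Z$. It is within 1 in each entry of a real matrix $Z^*$. Both are supported on the rows $J_0$, and
$$AZ^*=2^\beta\Omega,\qquad\|\Omega^T\Omega-I\|\le1/2.$$
Since $\|A(Z-Z^*)\|\le n2^b\le2^\beta/4$, the singular values of $\widetilde A=AZ$ lie in $[1,2^{\beta+1}]$. Hence $\widetilde A$ has the same real span as $A_{*J_0}$, and $\widetilde A^T\widetilde A$ is $O(b)$-tame.

Let $R$ be the set of the $k$ unfinished columns, and put
$$F=(\widetilde A^T\widetilde A)^{-1}\widetilde A^TA_{*R},\qquad B=A_{*R}-\widetilde AF,\qquad M=B^TB.$$
The columns of $B$ are the components of the unfinished columns orthogonal to the finished ones. Therefore $\|M\|\le2^{2b}$ and
$$\det M=\frac{\det(A^TA)}{\det(A_{*J_0}^TA_{*J_0})}\ge2^{-2nb}.$$

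Lemma 13 gives $J\subseteq R$ of size $\lceil k/2\rceil$ with $M_{JJ}\succeq2^{-2\tau}I$. Lemma 3 gives $Y$ with $\|Y^TM_{JJ}Y-I\|\le1/2$, so $\|Y\|\le2^{\tau+1}$. Append to $Z^*$ the block
$$2^\beta(I_{*J}-ZF_{*J})Y,$$
and append an integer approximation of it to $Z$. This appends $B_{*J}Y$ to $\Omega$. These columns are orthogonal to the earlier ones, so the invariant holds for $J_0\cup J$.

Since $\|F\|\le2^{O(b)}$, one stage increases $\log(1+\|Z\|)$ by $O(\tau)$. The values of $\tau$ grow geometrically, so the new block has $O(\tau)$-bit entries. All quantities in the stage are needed to only $\tilde O(nb/k)$ bits. Lemma 4(b) gives $F$. The products are covered by (F2), treating the blocks of $Z$ separately. ∎

**Theorem 15.** *If $A\in\mathbb Z^{n\times n'}$ has rank $n$ and $b$-bit entries, then $G(A)$ can be decomposed in $\tilde O(n'n^{\omega-1}b)$ bit operations.*

*Proof.* Apply Proposition 14 to $AA^T$. The resulting tame matrix $M=AA^TZ$ satisfies $\mathcal L(M)\subseteq\mathcal L(A)$. Apply Proposition 12 and Corollary 9. ∎

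This gives the Smith form of every matrix of full row or column rank. If $A$ is nonsingular and $(S,U,W)$ decomposes $G(A^T)$, then $AU^T\equiv0$ and $W^TU^T\equiv I$, with column $i$ taken modulo $s_i$. Up to reversing the order of the summands, this is the definition of $U^T$ being a Smith massager for $A$.

We also obtain $d=|\det A|=\prod s_i$. To find the sign, use a remainder tree [7] to find an odd prime $p\nmid d$ among the first $O(nb)$ primes. Then compute $\det A\bmod p$ in $O(n^\omega)$ field operations.

## 6. The Hermite form

Let $A\in\mathbb Z^{n'\times n}$ have rank $n$. Apply Theorem 15 to $A^T$, and let $g_1,\dots,g_n\in\Gamma$ be the columns of $U$. The row lattice of $A$ is the lattice of relations among the $g_i$. We use the divide-and-conquer splitting of Labahn and Storjohann [10], with Lemma 8 in place of their randomized steps.

Put $\Gamma_i=\langle g_i,\dots,g_n\rangle$ and $h_i=|\Gamma_i/\Gamma_{i+1}|$. Every $x\in\Gamma$ has a unique expansion $x=\sum z_jg_j$ with $0\le z_j<h_j$. Call $z$ its *digit vector*.

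The digit vector of $-g_i$ has zeros before position $i$ and $h_i-1$ in position $i$. Adding $\mathbf e_i$ to it gives a relation. These $n$ relations form a triangular matrix of determinant $\prod h_i=|\Gamma|$, so they are a basis of the relation lattice. Their off-diagonal entries are reduced, so they are the rows of the Hermite form.

It remains to compute the digit vectors of $n$ target elements. A recursive call receives a Smith group $\Gamma$, generators $g_1,\dots,g_m$ of it, and $n$ targets. The group has at most $m$ nontrivial summands. If $m=1$, the digits are found by modular division. Otherwise put $r=\lfloor m/2\rfloor$ and $K=\langle g_{r+1},\dots,g_m\rangle$, and proceed as follows.

1. Compute $\Gamma/K$ by Lemma 8(a). Map $g_1,\dots,g_r$ and the targets into it by Lemma 5(a). A recursive call gives the first $r$ digits of each target.
2. Subtract $\sum_{j\le r}z_jg_j$ from each target, using Lemma 5(a). The digit matrix has row weight at most $m+\log|\Gamma|$. The differences lie in $K$.
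3. Map the differences and $g_{r+1},\dots,g_m$ into a Smith group isomorphic to $K$, using Lemma 8(b). A recursive call gives the remaining digits.

Treat the targets in batches of $m$. Apart from its recursive calls, one call costs
$$\tilde O\big(nm^{\omega-2}(m+\log|\Gamma|)\big).$$
Since $|\Gamma|=|K|\,|\Gamma/K|$, the quantities $m+\log|\Gamma|$ sum to $O(nb)$ on each of the $O(\log2n)$ levels. The total is within budget. This proves Theorem 1 for the Hermite form of a matrix of full column rank.

## 7. Rank, principal minors and singular matrices

Compression extends to ill-conditioned matrices.

**Lemma 16.** *Let $A$ be a nonsingular integer matrix with $\|A\|\le2^b$. Let $1\le m\le n$ and $t=\lceil(nb/m)\log^22n\rceil$. In $\tilde O(n^\omega t)$ bit operations we can compute a positive integer $e$ and integer matrices with $eA^{-1}=N+QT^{-1}P$. Here $T$ has order at most $3m$, and all numbers have $O(t)$ bits.*

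*Proof.* Write $A^{-1}=Z\widetilde A^{-1}$ by Proposition 14. Proposition 12 and Lemma 10 give $e\widetilde A^{-1}=N_2+Q_2T_2^{-1}P_2$, with $T_2$ of order at most $2m$.

Choose $t'=O(t)$ so that $Z$ has column weight at most $mt'$, and expand the columns of $Z$ in signed digits in base $X=2^{t'}$. Let $N_1$ hold the lowest digits. Let $Q_1$ hold the other digit columns, indexed by $(i,r)$ with $r\ge1$. There are at most $m$ of these.

The equations $y_{i,1}=Xx_i$ and $y_{i,r+1}-Xy_{i,r}=0$ have the form $T_1y=P_1x$ with $T_1$ unit triangular. Their solution is $y_{i,r}=X^rx_i$, so $Z=N_1+Q_1T_1^{-1}P_1$. Multiplying the two expressions gives
$$eA^{-1}=N_1N_2+\begin{pmatrix}Q_1&N_1Q_2\end{pmatrix}\begin{pmatrix}T_1&-P_1Q_2\\0&T_2\end{pmatrix}^{-1}\begin{pmatrix}P_1N_2\\P_2\end{pmatrix}.\qquad∎$$

Consider a square integer matrix $M$ whose leading block of order $k\ge0$ is nonsingular. Start with $J=\{1,\dots,k\}$. For $j=k+1,\dots,n$, compute the pivot $\pi_j$, and add $j$ to $J$ if $\pi_j\ne0$. Call these rational numbers the *greedy pivots*.

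**Proposition 17.** *If $\|M\|\le2^b$, all greedy pivots can be computed exactly within budget.*

*Proof.* Let $c$ be chosen below. If the order is less than $c$, use fraction-free elimination. Otherwise split the indices after $k$ into at most $c$ consecutive blocks of size at most $m=\lceil n/c\rceil$, and process them in order.

For the current block $R$, compress $M_{JJ}^{-1}$ by Lemma 16. Form the matrix (5) with $B=M_{JR}$, $C=M_{RJ}$ and $D=M_{RR}$. The Schur complement of $T$ in it is $e(D-CM_{JJ}^{-1}B)$. So its greedy pivots after the block $T$ are $e$ times those of $M$ on $R$. Compute them recursively, divide by $e$, and update $J$.

The cost satisfies
$$\mathcal T(n,b)\le c\,\mathcal T(8n/c,\;\Lambda cb)+\tilde O(c^2n^\omega b),$$
where $\Lambda=O(\log^22n)$ is fixed using the original $n$. Choose $c\ge64$, polylogarithmic in that $n$, with $8^\omega\Lambda c^{2-\omega}\le1/2$. Again the sum of $n^\omega b$ at least halves at each level. Each level divides the order by at least $\sqrt c$ and multiplies the bit length by at most $c^2$. So bit lengths stay below $n^{O(1)}b$, and the total is within budget. ∎

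**Rank and definiteness.** For $M=A^TA$ and $k=0$, the final set $J$ is the lexicographically first column basis of $A$. Using $AA^T$ gives the row basis. The pivot columns of the Hermite form of $A$ are the columns $J$. They form the Hermite form of $A_{*J}$, which Section 6 computes.

For $M=A$, the successive products of the pivots are the leading principal minors, up to the first zero. A symmetric $A$ is positive definite exactly when all pivots are positive. It is positive semidefinite exactly when all pivots are nonnegative and $|J|=\operatorname{rank}A$. Indeed, these two conditions say that $A_{JJ}$ is positive definite with zero Schur complement, and they hold for every Gram matrix.

**The Smith form in general.** Let $A$ have rank $r\ge1$, row basis $R$ and column basis $J$. Then $A_{RJ}$ is nonsingular, and $A=FA_{R*}$ with $F=A_{*J}A_{RJ}^{-1}$. The nonzero invariant factors of $A$ are determined by $r$ and the torsion subgroup of its cokernel. Projection onto the coordinates $R$ identifies this subgroup with
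$$K=\{x\in\mathbb Z^r:Fx\text{ is integral}\}/\mathcal L(A_{R*}).$$
Thus $K$ is the common kernel of the characters of $G(A_{R*})$ given by the rows of $F$. It is therefore isomorphic to the quotient of the character group by these characters.

Compute a decomposition $(S,U,W)$ of $G(A_{R*})$. The characters have coordinates $s_iFw_i\bmod s_i$. To find them, write $A_{RJ}^{-1}=Z\widetilde A^{-1}$ by Proposition 14. The matrix $A_{*J}Z$ is computed by (F2) and has column weight $\tilde O(nb)$. Lemma 5(b), applied to $\widetilde A^T$, reduces its rows modulo the row lattice of $\widetilde A$. The result is a matrix $C$ with $O(b)$-bit entries and
$$C\widetilde A^{-1}\equiv F\pmod1.$$
Compute the integer vectors $s_iC\widetilde A^{-1}w_i$ by ranges, using (1), Lemma 4(b) and rounding. Lemma 8(a) then gives the invariant factors of $K$.

This completes the proof of Theorem 1. ∎

## 8. The inverse

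We prove Theorem 2 by computing each entry of $A^{-1}$ both modulo 1 and to within $1/4$. These two values determine it.

Write $A^{-1}=Z\widetilde A^{-1}$ by Proposition 14, and let $(S,U,W)$ decompose $G(\widetilde A)$.

*Fractional parts.* The matrix $V=\widetilde A^{-1}WS$ is integral. Lemma 4(b) computes it by ranges. The columns of $I-WU$ lie in $\mathcal L(\widetilde A)$, so $\widetilde A^{-1}\equiv VS^{-1}U\pmod1$. Hence
$$A^{-1}\equiv(ZV)S^{-1}U\pmod1.$$
Regard the rows of $V$ as elements of the Smith group. Lemma 5(a), applied to $Z^T$, computes $ZV$ with column $i$ reduced modulo $s_i$. Modulo 1, an entry of $A^{-1}$ is now a sum of $n$ fractions of total length $O(nb)$. Summing them in a balanced tree costs $\tilde O(nb)$.

*Approximations.* Let $\lambda_i$ be the largest bit length in column $i$ of $Z$. Precompute row $i$ of $\widetilde A^{-1}$ to within $2^{-\lambda_i}/(4n)$. By the block structure of $Z$, this takes $O(\log2n)$ applications of Lemma 4(b) to $\widetilde A^T$. An entry of $Z\widetilde A^{-1}$ is then obtained to within $1/4$ from one inner product. Its cost is $\tilde O\big(\sum_i(\lambda_i+b)\big)=\tilde O(nb)$.

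All preprocessing is within budget, and each entry costs $\tilde O(nb)$. ∎
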